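\documentclass[10pt,oneside]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eop}{\hfill\rule{1.5mm}{1.5mm}\medskip}
\newcommand{\pf}[1]{\medskip\noindent\textit{#1.} }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\begin{center}
{\LARGE\textbf{Rational algebraic models\\[2mm] of differentiable manifolds}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $M$ be a closed connected smooth manifold and let $k$ be a positive
integer. We prove that $M$ is $C^k$ diffeomorphic to a rational real
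algebraic set which is a $C^k$ submanifold of a Euclidean space. Thus
the rationality conjecture of Nash, false in class $C^\infty$, holds in
every finite class of differentiability and in every dimension.
\end{abstract}

\section{Introduction}

Every closed smooth manifold is diffeomorphic to a nonsingular real
algebraic set (\cite{Na}, \cite{To}), and it is natural to ask how
simple this set can be. (For the dimension of the ambient space the
answer was recently found in \cite{Ban}.) Nash conjectured in \cite{Na}
that a connected manifold can always be represented by a rational
variety. The conjecture has been examined from several sides (see
\cite{AK1}, \cite{BM}, \cite{Ko1}, \cite{Ko2}, \cite{Mi} and the survey
\cite{Ma}).

For nonsingular projective varieties it fails in every dimension
$n\geq 2$, by theorems of Comessatti, Koll\'ar, Viterbo and Eliashberg
(see \cite{Ma}). In dimension three it becomes true if one gives up
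either projectivity \cite{Ko2} or nonsingularity: Benedetti and Marin
\cite{BM} showed that every closed connected $3$-manifold is
homeomorphic to a singular rational algebraic set. In arbitrary
dimension Mikhalkin \cite{Mi} proved the topological counterpart of the
conjecture, in which birational maps are replaced by blow-ups and
blow-downs of smooth manifolds. We know of no published theorem giving
singular rational models beyond dimension three, or giving such models
together with their differentiable structure.

Here we prove that, for every finite $k$, every closed connected smooth
manifold $M$ is $C^k$ diffeomorphic to a rational algebraic set $X$
which is a $C^k$ submanifold of its ambient space (see
Theorem~\ref{main}). So $X$ is in general singular in the algebraic
sense, but its singularities are invisible to $k$ derivatives, and $X$
determines the smooth structure of $M$. This is best possible, since one
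cannot take $k=\infty$ (Remark~\ref{sharp}). We show in addition that
all the mod $2$ homology of $X$ is algebraic. Such models were known to
exist up to homeomorphism \cite{AK2}, while nonsingular ones need not
exist \cite{BD}. Moreover, the rational class can be replaced by the
birational class of any compact connected nonsingular algebraic set of
the same dimension whose mod $2$ homology is algebraic.

As in \cite{BM}, we realize algebraically a sequence of topological
blow-ups and blow-downs. The centres provided by Mikhalkin's theorem are
arbitrary manifolds, and we first replace them by real toric manifolds
(Proposition~\ref{chain}). We then show that a suitable class of $C^k$
algebraic models is preserved by a blow-up, and by a blow-down, with
such a centre (Proposition~\ref{step}). The main point is that the new
centre has to be given by transversal rational equations, although it
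meets the singularities created at the earlier steps
(Claim~\ref{sections}).

It follows from Theorem~\ref{main} that every closed connected smooth
$n$-dimensional submanifold of $\R^p$, where $p\geq 2n+1$, is a $C^k$
limit of rational algebraic subsets of $\R^p$ (Corollary~\ref{co}).
Section~\ref{prel} collects the known facts that we need, and the main
results are proved in Section~\ref{mainproof}.

\section{Preliminaries}\label{prel}

Homology and cohomology have coefficients in $\mathbf{Z}/2$, and smooth
means $C^\infty$. Algebraic sets are real. A map on a subset $S$ of
$\R^p$ is regular if its components are quotients of polynomials whose
denominators have no zero in $S$. Projective spaces and Grassmannians
are regarded as algebraic sets of orthogonal projectors. A vector bundle
on $S$ is algebraic if it is induced from a tautological bundle by a
regular map. Two irreducible algebraic sets are birational if their
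function fields are isomorphic over $\R$, and a set birational to $\R^n$
is rational.

We use freely Hironaka's resolution of singularities and of
indeterminacies \cite{Hi}, and the fact that $C^k$ manifolds which are
$C^1$ diffeomorphic are $C^k$ diffeomorphic. On a compact $C^k$
submanifold of $\R^p$ polynomials are dense among $C^k$ functions.
Hence, after applying the projector, regular sections of an algebraic
vector bundle are dense among its $C^k$ sections.

\subsection{Algebraic cycles}

A compact semialgebraic set $V$ is \emph{totally algebraic} if $H_*(V)$
is spanned by classes $\gamma_*[\Gamma]$, where $\Gamma$ is a compact
nonsingular algebraic set and $\gamma:\Gamma\to V$ is regular. If $V$ is
algebraic, this means that $H_*(V)$ is spanned by algebraic subsets.

For a compact nonsingular algebraic set $Y$, the Poincar\'e duals of the
classes $\gamma_*[\Gamma]$ span a subring $H^*_{alg}(Y)$, which is
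respected by pull-backs under regular maps. A line bundle on $Y$ is
isomorphic to an algebraic one if and only if its first Stiefel--Whitney
class lies in $H^1_{alg}(Y)$ (see \cite{BCR}, Sections 11.3 and 12.4).
Poincar\'e duality and the projection formula give the following

\begin{lemma}\label{degree}
Let $V$ be a compact connected semialgebraic $C^1$ submanifold of
$\R^p$. Suppose that there are a compact nonsingular algebraic set $Y$
of the same dimension and a regular map $\pi:Y\to V$ of degree one
mod~$2$, with $\pi^*H^*(V)\subset H^*_{alg}(Y)$. Then $V$ is totally
algebraic.
\end{lemma}

We also need two standard ingredients of Tognoli's theorem (see
\cite{AK3}, Sections 2.7 and 2.8).

\begin{theorem}\label{bordism}
(i) A continuous map from a closed smooth manifold to a totally
algebraic set is bordant to a regular map defined on a compact
nonsingular algebraic set.

(ii) Let $\Gamma$ be a nonsingular algebraic subset of a sphere. A
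smooth function on the sphere whose restriction to $\Gamma$ is regular
is a $C^\infty$ limit of regular functions with the same restriction.
\end{theorem}

\subsection{Constructible sets}

A set is \emph{constructible} if it is a finite Boolean combination of
algebraic sets. Such a set contains a Zariski dense open subset of every
irreducible component of its Zariski closure.

\begin{lemma}\label{image}
The image of a constructible set under an injective regular map is
constructible.
\end{lemma}

Indeed, a constructible set is a finite disjoint union of sets biregular
to algebraic sets. So on every irreducible algebraic subset of the
target the number of preimages is generically constant mod $2$
(\cite{AK3}, Proposition 2.3.2), and Noetherian induction applies.

For an integer valued semialgebraic function $\varphi$ on $\R^p$, let
$\Lambda\varphi(x)$ be its Euler integral over a small sphere centred at
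$x$. We use the following facts about the class of algebraically
constructible functions (\cite{MP}, Lemma 2.2 and Theorem 2.5). This
class is preserved by $\frac12\Lambda$, and it contains the
characteristic function $\mathbf{1}_A$ of a semialgebraic set $A$ if and
only if $A$ is constructible.

\begin{lemma}\label{normal}
If $V\subset\R^p$ is a compact constructible $C^1$ submanifold, then the
set $\{(x,w):x\in V,\ w\perp T_xV\}$ is constructible.
\end{lemma}

\pf{Proof} Let $d=\dim V$. The set
$$A=\{(x,v,t):t\neq 0,\ x\in V,\ x+tv\in V\}$$
is constructible, and its closure is $\overline A=A\cup(TV\times\{0\})$.
Writing $V$ locally as a graph, we see that the pair
$(\overline A,TV\times\{0\})$ is locally semialgebraically homeomorphic
to $(\R^{2d+1},\R^{2d})$. Hence
$\frac12\Lambda\mathbf{1}_A=\mathbf{1}_{\overline A}$, and $TV$ is
constructible. Therefore so is the set of triples $(x,Q,w)$, where $Q$
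is an orthogonal projector of rank $d$ whose columns lie in $T_xV$, and
$Qw=0$. It remains to forget $Q$ and apply Lemma~\ref{image}.\eop

\subsection{Regulous functions}

Let $X\subset\R^p$ be a constructible $C^k$ submanifold. We denote by
$\cR^k(X)$ the ring of $C^k$ functions on $X$ which are regular on each
member of some finite partition of $X$ into Zariski locally closed sets.
These functions have constructible graphs. The elements of
$\cR^k(\R^p)$ are the $k$-regulous functions, and the next result comes
from \cite{FHMM} (Sections 4 and 6).

\begin{theorem}\label{zeros}
Every closed constructible subset of $\R^p$ is the zero set of a
function in $\cR^k(\R^p)$.
\end{theorem}

The \L ojasiewicz inequality (\cite{BCR}, Section 2.6), applied to a
function and to its derivatives, yields

\begin{lemma}\label{flat}
Let $X$ be a compact semialgebraic $C^k$ manifold. Let $\rho$ and $u$ be
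semialgebraic $C^k$ functions on $X$ and on $X\setminus\rho^{-1}(0)$
respectively. Then $\rho^ju$, extended by zero, is of class $C^k$ for
all large $j$.
\end{lemma}

\subsection{Blow-ups and toric manifolds}\label{toric}

The real blow-up of a closed smooth manifold $M$ along a closed
submanifold $C$ is denoted by $\Bl_CM$. The line bundle of a
hypersurface $H$ is denoted by $\cO(H)$.

\begin{theorem}[Mikhalkin \cite{Mi}]\label{mik}
Any two closed connected smooth manifolds of the same dimension are
joined by a finite sequence of blow-ups and blow-downs along closed
smooth submanifolds.
\end{theorem}

Let $Z\subset C\subset M$ be closed submanifolds. Let $\nu$ be the
normal bundle of $Z$ in $C$, and $N$ that of $C$ in $M$. The strict
transform $C'\subset\Bl_ZM$ of $C$ is $\Bl_ZC$. Its normal bundle is the
pull-back of $N$ tensored with $\cO(E)$, where $E\subset\Bl_ZC$ is the
exceptional divisor. The preimage $Z'=\PP(N)|_Z$ of $Z$ in $\Bl_CM$ has
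normal bundle $\cO(-1)\oplus\nu$. Moreover,
\begin{equation}\label{commute}
\Bl_{C'}\Bl_ZM\cong\Bl_{Z'}\Bl_CM.
\end{equation}
Indeed, if locally $C=\{y=0\}$ and $Z=\{u=y=0\}$, both sides are the
closure of the graph of $([u:y],[y])$.

\begin{lemma}\label{split}
Finitely many vector bundles on a closed connected manifold become sums
of line bundles after a finite sequence of blow-ups.
\end{lemma}

To see this, choose a nonsingular algebraic model on which the bundles
are algebraic \cite{BT}, take rational sections of their flag bundles,
and resolve the indeterminacies.

By a \emph{toric manifold} we mean the set of real points of the
nonsingular projective toric variety given by a fan. It is connected,
and its cohomology ring is generated by the classes of the invariant
prime divisors \cite{DJ}. A \emph{toric pair} $(F,N)$ consists of a
toric manifold $F$ and a nonzero direct sum $N$ of toric line bundles on
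$F$. The total space of $N$ is a toric variety, with a torus
$T=(\R^*)^m$. Both $\overline N=\PP(N\oplus\R)$ and $\Bl_F\overline N$
are toric manifolds with the same torus. A proper orbit closure in a
toric manifold forms a toric pair with its normal bundle.

The following form of the weak factorization theorem (cf.~\cite{Wl}) is
the equivariant case of \cite{AKMW}, Theorem 0.3.1.

\begin{theorem}\label{weak}
Two toric manifolds with the same torus and with a common invariant open
subset $U$ are joined, through toric manifolds, by blow-ups and
blow-downs along orbit closures disjoint from $U$.
\end{theorem}

Finally, we recall homogeneous coordinates \cite{Cox}. Let $W$ be a
nonsingular toric variety without torus factors, and let the line
bundles $\Lambda_1,\ldots,\Lambda_r$ form a basis of its Picard group.
Each invariant prime divisor is the zero set of a section $x_i$ of a
tensor product of powers of the $\Lambda_j$. Suppose that we are given
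line bundles $L_1,\ldots,L_r$ on some space, and sections of the
corresponding products. On the open set where the simultaneous vanishing
of these sections is as allowed by the fan, they define a map to $W$,
which pulls $(\Lambda_j,x_i)$ back to the given data. This map is
regular if the bundles are algebraic and the sections are regular.

\section{Rational models of manifolds}\label{mainproof}

Our main result reads as follows.

\begin{theorem}\label{main}
Let $Y_0$ be a compact connected nonsingular algebraic set of dimension
$n\geq1$ which is totally algebraic, for instance $Y_0=\RP^n$. Let $M$
be a closed connected smooth $n$-manifold and let $k$ be a positive
integer. Then there is a compact irreducible algebraic subset $X$ of
some $\R^p$ such that $X$ is a $C^k$ submanifold of $\R^p$ which is
$C^k$ diffeomorphic to $M$, $X$ is birational to $Y_0$, and $X$ is
totally algebraic.
\end{theorem}

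We fix $Y_0$ and $k$, and we may assume that $k\geq2$. The theorem rests
on two propositions, one topological and one algebraic. Call a closed
submanifold $C\subset M$ \emph{good} if $C$ with its normal bundle is
isomorphic to a toric pair and the restriction $H^1(M)\to H^1(C)$ is
surjective.

\begin{proposition}\label{chain}
Any two closed connected smooth manifolds of the same dimension are
joined by a finite sequence of blow-ups and blow-downs with good
centres.
\end{proposition}

By a \emph{model} of a closed connected $n$-manifold $M$ we mean a
compact constructible $C^k$ submanifold $X$ of some $\R^p$, $C^k$
diffeomorphic to $M$, with the following properties:

\smallskip\noindent
(a) there are a compact nonsingular algebraic set $Y$, birational to
$Y_0$, and a regular surjection $\pi:Y\to X$, birational as a map to the
Zariski closure of $X$, such that $\pi^*H^*(X)\subset H^*_{alg}(Y)$;

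\smallskip\noindent
(b) every line bundle on $X$ is isomorphic to an algebraic one.

\smallskip\noindent
The map $\pi$ is a homeomorphism over some nonempty open subset of $X$,
so it has degree one. By Lemma~\ref{degree}, every model is totally
algebraic.

\begin{proposition}\label{step}
Let $C$ be a good submanifold of a closed connected $n$-manifold $M$.
Then $M$ has a model if and only if $\Bl_CM$ has a model.
\end{proposition}

\pf{Proof of Proposition \ref{chain}} Write $M\sim M'$ if the closed
manifolds $M$ and $M'$ are joined by diffeomorphisms and by blow-ups and
blow-downs with good centres. A vector bundle $N$ of positive rank over
a closed manifold $C$ will be called \emph{harmless} if $M\sim\Bl_CM$
whenever $C$ lies in a closed manifold $M$ with normal bundle $N$. By
Theorem~\ref{mik} it suffices to show that all such bundles are
harmless. We shall use the following consequence of (\ref{commute}):

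\smallskip\noindent
(*) if $M\sim\Bl_ZM$, $\ \Bl_CM\sim\Bl_{Z'}\Bl_CM$ and
$\Bl_ZM\sim\Bl_{C'}\Bl_ZM$, then $M\sim\Bl_CM$.

\begin{claim}\label{toricpair}
Every toric pair is harmless.
\end{claim}

\pf{Proof of Claim \ref{toricpair}} Let $C\subset M$ form a toric pair
with its normal bundle $N$. Suppose that $C\to F$ is a toric fibre
bundle over a toric manifold, such that $H^1(C)$ is spanned by the
images of $H^1(M)$ and $H^1(F)$. One can always take $F=C$. Let $r$ be
the number of invariant prime divisors of $F$ whose classes, pulled back
to $C$, do not extend to $M$. We show that $M\sim\Bl_CM$ by induction on
$\dim F$ and, for fixed $\dim F$, on $r$.

If $r=0$, then $C$ is good. Otherwise let $D$ be one of these divisors
and put $Z=C|_D$. Every invariant prime divisor of $Z$ is cut out
transversally by one of $C$, so $H^1(C)\to H^1(Z)$ is surjective. Hence
$H^1(Z)$ is spanned by the images of $H^1(M)$ and $H^1(D)$. Next,
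$H^1(Z')$ is spanned by $H^1(Z)$ and the class of the exceptional
divisor of $\Bl_CM$. Thus the induction hypothesis applies to the
bundles $Z\to D$ and $Z'\to D$. It also applies to $C'\cong C$, whose
normal bundle is $N\otimes\cO(Z)$. Indeed, the class of $Z$ extends to
$\Bl_ZM$ as the class of the exceptional divisor, so $r$ has dropped.
Now use (*).\eop

\pf{Proof of Proposition \ref{chain} (continuation)} Let $(F,N)$ be a
toric pair. Let a product $G$ of orthogonal groups act smoothly on $N$
by vector bundle automorphisms, in such a way that the diagonal matrices
act through the torus $T$ of $N$. If $P$ is a principal $G$-bundle over
a closed $d$-manifold $B$, we call the vector bundle
$$N_P=P\times_GN\longrightarrow F_P=P\times_GF$$
a \emph{family of level $d$}. Every vector bundle over a closed manifold
is a family, with $F$ a point. We prove by induction on $d$ that all
families are harmless. Since the components of a centre can be blown up
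one at a time, it suffices to consider connected bases. The case $d=0$
is Claim~\ref{toricpair}. From now on let $d\geq1$, and assume that
families of level smaller than $d$ are harmless.

\begin{claim}\label{base}
Let $N_P$ be a family of level $d$ over $B$, let $L$ be a line bundle on
$B$, and let $\beta:\Bl_AB\to B$ be a blow-up. Then $N_P$ is harmless if
and only if $N_P\otimes L$ is. Moreover, $N_P$ is harmless if
$\beta^*N_P$ is.
\end{claim}

\pf{Proof of Claim \ref{base}} Let $C=F_P$ and $Z=C|_A$, and let $a$ be
the codimension of $A$. The normal bundles of $Z$ and $Z'$ are families
over $A$. Their group is $G\times O(a)$, and their toric pairs are
$(F,N\oplus\R^a)$ and $(\PP(N),\cO(-1)\oplus\R^a)$. By (*), $N_P$ is
harmless if $\beta^*N_P\otimes\cO(E)$ is. The latter is again a family,
with group $G\times O(1)$.

Now $L\cong\cO(H)$ for some hypersurface $H$, and $L\otimes L$ is
trivial. Taking $A=H$ we obtain the first assertion, and the second one
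follows.\eop

By Claim~\ref{base} and Lemma~\ref{split}, we need only consider
families whose group is $\Delta=\{\pm1\}^m\subset T$. For a principal
$\Delta$-bundle $P$ and a toric manifold $V$ with torus $T$, put
$V_P=P\times_\Delta V$.

\begin{claim}\label{replace}
Let $P$ and $P'$ be principal $\Delta$-bundles over closed $d$-manifolds
$B$ and $B'$. Let $H\subset B$ be a closed hypersurface and
$A\subset B'$ a closed subset. Suppose that $B\setminus H$ is identified
with $B'\setminus A$, and that the associated principal $T$-bundles are
identified over this set. Assume that, for every toric manifold $V$ with
torus $T$, the resulting identification of open subsets of $V_P$ and
$V_{P'}$ is a composition of blow-ups and blow-downs, whose centres miss
these open subsets and have families of level smaller than $d$ as normal
bundles. If $N_{P'}$ is harmless, then so is $N_P$.
\end{claim}

\pf{Proof of Claim \ref{replace}} Put $L=\cO(H)$ and $C=F_P$. By
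Claim~\ref{base}, it is enough to consider a manifold $M$ in which a
neighbourhood of $C$ is the total space of $N_P\otimes L$. Our first aim
is to complete the fibres of $N_P$ over a neighbourhood of $H$.

Identify a tubular neighbourhood of $H$ with a disc bundle in $L|_H$,
with fibre coordinate $t$. Let $s$ be a section of $L$ which vanishes
only on $H$ and equals $t$ near $H$. Near $Z=C|_H$, the manifold $M$ is
a bundle over $H$ with fibre $N\times\R$ and group
$\Delta\times\{\pm1\}\subset T\times\R^*$. The exceptional divisor of
$M_1=\Bl_ZM$ is
$$E_1=\PP\bigl((N_P\otimes L)\oplus L\bigr)|_H=\overline N_P|_H.$$
Let $M_2$ be the blow-up of $M_1$ along the hypersurface at infinity
$Z_\infty=\PP(N_P)|_H$ of $E_1$. Fibrewise both centres are orbit
closures, so their normal bundles are families of level $d-1$. The same
holds for $Z'$, and $Z_\infty$ misses the strict transform of $C$, which
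we still denote by $C$. In view of (\ref{commute}),
\begin{equation}\label{two}
M\sim M_2\quad\mbox{and}\quad\Bl_CM\sim\Bl_CM_2.
\end{equation}

Choose a $\Delta$-invariant metric on $N$. Let $\omega(y)$ be a smooth
positive function of $|y|$, equal to $1$ for $|y|\leq1$ and to $|y|^2$
for $|y|\geq2$. Over the tubular neighbourhood of $H$ consider the map
$$\iota:N_P\to M,\qquad
\iota(y,t)=\bigl(ty/\omega(y),\ t/\omega(y)\bigr).$$
In the chart of $M_1$ given by the ratio of the two coordinates, $\iota$
reads $(y,t)\mapsto(y,t/\omega(y))$. Near infinity write
$y=\theta/\sigma$ with $|\theta|=1$. Then
$\iota=(t\sigma\theta,\,t\sigma^2)$, and $(\theta,\sigma,t)$ are
precisely the coordinates of a chart of the second blow-up. Hence
$\iota$ lifts to a map from a neighbourhood of $\overline N_P|_H$ in
$\overline N_P$ to $M_2$. The lift is a local diffeomorphism along
$\overline N_P|_H$ and maps this set bijectively onto the strict
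transform of $E_1$. For $|y|\leq1$ it agrees with the lift of
$y\mapsto y\otimes s$, which is defined over all of $B$. Together these
maps identify an open neighbourhood $W$ of the compact set
$C\cup\overline N_P|_H$ in $\overline N_P$ with an open subset of $M_2$.

The modifications given by the hypothesis for $V=\overline N$ take place
over $H$, so they can be carried out in $W\subset M_2$. They produce a
manifold $M_3\sim M_2$ which contains $F_{P'}$ with normal bundle
$N_{P'}$. Similarly, the modifications for $V=\Bl_F\overline N$ can be
carried out in $\Bl_CW\subset\Bl_CM_2$, and they produce
$\Bl_{F_{P'}}M_3$. Therefore
$$M_2\sim M_3\sim\Bl_{F_{P'}}M_3\sim\Bl_CM_2,$$
and (\ref{two}) completes the proof.\eop

\pf{Proof of Proposition \ref{chain} (end)} We apply
Claim~\ref{replace} twice. First let $H\subset B$ be a hypersurface and
let $\lambda:\R^*\to T$ be one of the coordinate subgroups. Let $P'$ be
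obtained by multiplying the transition functions of $P$ by
$\lambda(\pm1)$, where $\pm1$ are the transition functions of $\cO(H)$.
With $s$ as above, $\lambda(s)$ identifies the associated $T$-bundles
over $B\setminus H$. Near $H$, the identification of $V_P$ with $V_{P'}$
is the family over $H$ induced by the map
$$V\times\R^*\to V\times\R^*,\qquad(v,t)\mapsto(\lambda(t)v,t).$$
Glue $V\times(\RP^1\setminus\{0\})$ to $V\times\R$ by this map. The
result is a toric manifold with torus $T\times\R^*$, which shares with
$V\times\RP^1$ the open set $\{t\neq0\}$. Theorem~\ref{weak} joins the
two by blow-ups and blow-downs along orbit closures missing this set.
All of them are equivariant under $\Delta\times\{\pm1\}$, so they can be
performed fibrewise over $H$. The normal bundles of the resulting
centres are families of level $d-1$. Thus $N_P$ is harmless if $N_{P'}$
is. After $m$ such steps $P$ becomes trivial, and only the products
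$N\times B$ remain to be treated.

Secondly, let $\widetilde B=\Bl_AB$. Then $V\times\widetilde B$ is the
blow-up of $V\times B$ along $V\times A$, whose normal bundle is a
family of level $\dim A$. Apply Claim~\ref{replace} with $H$ equal to
the exceptional divisor of $\widetilde B$. It shows that
$N\times\widetilde B$ is harmless if $N\times B$ is. The converse is
contained in Claim~\ref{base}. By Theorem~\ref{mik}, we may therefore
assume that $B=\RP^d$. But $(F\times\RP^d,N\times\RP^d)$ is a toric
pair, so Claim~\ref{toricpair} applies.\eop

\pf{Proof of Proposition \ref{step}} We begin with a version of
Tognoli's argument \cite{To} for a singular target. As in that argument,
the unwanted components of an auxiliary set are discarded by means of a
function which is close to a coordinate on the wanted components and
large on the others (for a complex analogue see \cite{Bi}).

\begin{claim}\label{tognoli}
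Let $V\subset\R^p$ be a compact constructible $C^2$ submanifold which is
totally algebraic, and let $M$ be a closed smooth manifold. Every $C^1$
embedding $f:M\to V$ is a $C^1$ limit of embeddings $M\to V$ with
constructible images.
\end{claim}

\pf{Proof of Claim \ref{tognoli}} By Theorem~\ref{bordism}, $f$ is
bordant to a regular map $\gamma:\Gamma\to V$, where
$\Gamma\subset\R^m$ is a compact nonsingular algebraic set. Take $m$
large and embed the double $D$ of the bordism in $\R^m\times\R$. We do
this so that $D$ meets $\R^m\times\{0\}$ in $M\sqcup\Gamma$ and
coincides with $(M\sqcup\Gamma)\times\R$ near this hyperplane.

Choose $\varepsilon>0$ such that $(v,w)\mapsto v+w$ is a $C^1$
diffeomorphism from the set of normal vectors to $V$ of length less than
$2\varepsilon$ onto the $2\varepsilon$-neighbourhood of $V$. Choose a
smooth map $\Phi_0:D\to\R^p$ which equals $\gamma$ on $\Gamma$, is $C^1$
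close to $f$ on $M$, and stays within $\varepsilon/2$ of $V$.

Let $U$ be a compact tubular neighbourhood of $D$, with nearest point
retraction $r$. For $x\in U$ let $A_0(x)$ be the orthogonal projector
onto the normal space of $D$ at $r(x)$. Put $\sigma_0(x)=x-r(x)$, and
let $\tau_0$ be the last coordinate. The maps $A_0$, $\sigma_0$,
$\Phi_0\circ r$, $\tau_0$ are regular on $\Gamma$, and $\sigma_0$,
$\tau_0$ vanish there. Regard $\R^{m+1}$ as a Zariski open subset of the
sphere $S^{m+1}$. By Theorem~\ref{bordism} there are regular maps $A$,
$\sigma$, $\Phi$, $\tau$ on $S^{m+1}$, with $A$ symmetric, which are
$C^\infty$ close to these four maps on $U$ and agree with them on
$\Gamma$.

Let $\mathbf G$ be the Grassmannian of projectors of the same rank as
$A_0$. By Lemma~\ref{normal}, the compact set
$$Z=\{(x,Q,v)\in S^{m+1}\times\mathbf G\times V:\
QA(x)=A(x)Q,\ Q\sigma(x)=0,\ \Phi(x)-v\perp T_vV\}$$
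is constructible. Let $Z_0$ be its part on which $x\in U$,
$\|Q-A_0(x)\|\leq1/2$ and $|\Phi(x)-v|\leq\varepsilon$.

On $Z_0$, the projector $Q$ is the spectral projector $Q(x)$ of $A(x)$
for the eigenvalues near $1$, because every other projector commuting
with $A(x)$ is at distance $1$ from $Q(x)$. Also, $v$ is the point of
$V$ nearest to $\Phi(x)$. The equation $Q(x)\sigma(x)=0$ is a small
perturbation of a transversal equation of $D$. So it defines a manifold
$D'$ in the interior of $U$, which is $C^\infty$ close to $D$. Hence
$Z_0$ is open and closed in $Z$, and it is the graph of a $C^1$ map on
$D'$. It contains the algebraic set
$$\Gamma^+=\{(x,A_0(x),\gamma(x)):x\in\Gamma\}.$$

Let $\rho\geq0$ be a polynomial whose zero set is $\Gamma^+$. Choose a
polynomial $b$ which is $C^1$ close to zero near $Z_0$, and so large on
the compact set $Z\setminus Z_0$ that $u=\tau+\rho b$ is positive there.
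The zero set of $u$ on $Z$ is then a $C^1$ hypersurface of $Z_0$. When
$Z_0$ is identified with $D$, this hypersurface is $C^1$ close to
$M\sqcup\Gamma$. Its part near $\Gamma$ is a graph over $\Gamma$ and
contains $\Gamma^+$, so it equals $\Gamma^+$. The remaining part is
therefore constructible, and its projection to $V$ is $C^1$ close to
$f$. This projection is an embedding, and Lemma~\ref{image}
applies.\eop

Next we pass from functions with constructible graphs to regulous
functions, keeping only their signs. (Signs of regulous functions are
studied in \cite{Mo}.)

\begin{claim}\label{sign}
Let $X\subset\R^p$ be a compact constructible set and let
$\varphi:X\to\R$ be a continuous function with constructible graph. Then
some $a\in\cR^k(\R^p)$ has the same sign ($-1$, $0$ or $1$) as $\varphi$
at every point of $X$.
\end{claim}

\pf{Proof of Claim \ref{sign}} We use induction on $d=\dim X$, starting
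from the empty set. The Zariski closure $G$ of the graph differs from
the graph by a set of dimension less than $d$. Let $V$ be a
$d$-dimensional irreducible component of the Zariski closure of $X$. The
ideal of $G\cap(V\times\R)$ generates in $\R(V)[w]$ the ideal of a monic
squarefree polynomial $P$. For $x$ outside a proper algebraic subset of
$V$, the number $\varphi(x)$ is the only real root of $P(x,\cdot)$, and
it is simple. So $-P(x,0)$ has the sign of $\varphi(x)$.

Multiply $-P(x,0)$ by the square of its denominator, and by the square
of a polynomial which vanishes on the other components but not on $V$.
Summing over all $V$, we obtain a polynomial $h$ which has the sign of
$\varphi$ on $X\setminus S$, where $S$ is algebraic and $\dim S<d$.
After multiplication by a nonnegative polynomial with zero set $S$, we
may assume that $h=0$ on $S$.

By induction, some $b\in\cR^k(\R^p)$ has the sign of $\varphi$ on
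$X\cap S$. By Theorem~\ref{zeros}, some nonnegative
$\rho\in\cR^k(\R^p)$ has the zero set $Z=\varphi^{-1}(0)$. The set
$$K=\{x\in X\setminus Z:\ b(x)\varphi(x)\leq0\}$$
misses $S$, and its closure lies in $K\cup Z$. Hence all zeros of $h$ in
$\overline K$ are zeros of $\rho$. By the \L ojasiewicz inequality there
are $j\geq1$ and $\varepsilon>0$ with $\varepsilon\rho^j|b|<|h|$ on $K$.
Put $a=h+\varepsilon\rho^jb$. This function vanishes on $Z$ and has the
sign of $h$, hence of $\varphi$, on $K$. At all other points of $X$ we
have $h\varphi\geq0$ and $\rho^jb\varphi>0$.\eop

The last part of the next proof uses the principle that, for homogeneous
targets, homotopy implies approximation (see \cite{BK}, \cite{Ku}).

\begin{claim}\label{sections}
Let $X$ be a model, let $\xi\subset X\times\R^m$ be an algebraic vector
bundle of positive rank, and let $S$ be the unit sphere bundle of
$\R\oplus\xi$. Every $C^k$ section $f$ of $S$ is a $C^k$ limit of
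sections of $S$ with components in $\cR^k(X)$.
\end{claim}

\pf{Proof of Claim \ref{sections}} The set $S$ is a compact
constructible $C^k$ submanifold. Let $e$ be its section $(1,0)$, and let
$\pi:Y\to X$ be as in (a). The pull-back $\pi^*S$ is a compact
nonsingular algebraic set, which maps onto $S$ with degree one. By the
Leray--Hirsch theorem, $H^*(S)$ is generated by $H^*(X)$ and the class
dual to $e$. These classes become algebraic on $\pi^*S$. So $S$ is
totally algebraic by Lemma~\ref{degree}.

An embedding which is $C^1$ close to a section has as its image the
graph of a section. By Claim~\ref{tognoli}, $f$ is therefore homotopic
to a section $\varphi=(\varphi_0,\varphi')$ with constructible graph. By
Lemma~\ref{image}, all components of $\varphi$ have constructible
graphs.

Apply Claim~\ref{sign} to the $m$ components of $\varphi'$, and project
the resulting vector orthogonally to $\xi$. We get a section $a$ of
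$\xi$, with components in $\cR^k(X)$, such that $a=0$ where
$\varphi'=0$, and $\langle a,\varphi'\rangle>0$ elsewhere. By
Theorem~\ref{zeros}, the set $C_-=\{\varphi=-e\}$ is the zero set of a
nonnegative $\rho\in\cR^k(X)$. Put $g_*=-e$ on $C_-$, and
$$g_*=\frac{(1-|z|^2,\ 2z)}{1+|z|^2},\qquad z=a/\rho^j,$$
on $X\setminus C_-$. Near $C_-$ the section $a$ has no zeros outside
$C_-$, and there
$$g_*=\frac{(|w|^2-1,\ 2w)}{|w|^2+1},\qquad w=\rho^ja/|a|^2.$$
So by Lemma~\ref{flat} (applied with a denominator made nonzero away
from $C_-$, such as $|a|^2+(\varphi_0+1+|\varphi_0+1|)\chi$ for a
semialgebraic cut-off $\chi$ vanishing near $C_-$, or simply in charts
near $C_-$), the components of $g_*$ lie in $\cR^k(X)$ for large $j$.
The sections $g_*$ and $\varphi$ agree where $\varphi'=0$. Elsewhere
their $\xi$-components have positive scalar product. Thus they are
nowhere antipodal, and $g_*$ is homotopic to $f$.

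Choose $C^k$ sections $g_*=f_0,f_1,\ldots,f_r=f$ of $S$ such that
consecutive ones are nowhere antipodal. The matrices
$$A_i=\frac{f_if_{i-1}^{\,t}-f_{i-1}f_i^{\,t}}
{1+\langle f_{i-1},f_i\rangle}$$
are skew-symmetric, and the Cayley transform $c(A)=(I-A)^{-1}(I+A)$
satisfies $c(A_i)f_{i-1}=f_i$. Let $Q$ be the projector onto
$\R\oplus\xi$, and let $A_i'$ be skew-symmetric polynomial matrices
$C^k$ close to $A_i$ on $X$. The matrices $c(QA_i'Q)$ are regular and
orthogonal, and they preserve $\R\oplus\xi$. Hence
$c(QA_r'Q)\cdots c(QA_1'Q)g_*$ is the required approximation.\eop

\pf{Proof of Proposition \ref{step} (continuation)} Suppose that $X$ is
a model of $M$, and identify the two by a $C^k$ diffeomorphism. We
construct a model of $\Bl_CM$.

The normal bundle of $C$ is a sum of line bundles, and each of them
extends to $M$. By (b) it is isomorphic to $\xi|_C$, for some algebraic
bundle $\xi\subset X\times\R^m$. Let $S$ and $e$ be as above. The
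Pontryagin--Thom construction gives a $C^k$ section $f$ of $S$ which is
transversal to $e$ and meets it exactly over $C$. The map
$$\kappa:\PP(\xi\oplus\R)\to S,\qquad
\kappa[y:t]=\frac{(|y|^2-t^2,\ 2ty)}{|y|^2+t^2},$$
is the blow-up of $S$ along $e$. So it is transversal to the graph of
$f$, and the preimage of this graph is $\Bl_CM$.

Let $g=(g_0,g')$ be a close approximation of $f$ given by
Claim~\ref{sections}, and let
$$\widetilde X=\kappa^{-1}(\mathrm{graph}\,g)\subset X\times\RP^m.$$
This is a compact constructible $C^k$ submanifold. By transversality it
is isotopic in $\PP(\xi\oplus\R)$ to $\kappa^{-1}(\mathrm{graph}\,f)$.
Hence it is diffeomorphic to $\Bl_CM$.

Let $R$ be the subring of $H^*(\Bl_CM)$ generated by $H^*(M)$ and the
class of the exceptional divisor $E$. Since $H^*(C)$ is generated by
$H^1(C)$ and $C$ is good, $R$ restricts onto $H^*(E)$. A class which
vanishes on $E$ comes from $H^*(\Bl_CM,E)=H^*(M,C)$, so it lies in $R$.
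Thus $R$ is the whole ring. The divisor $E=\{t=0\}$ is dual to the first
Stiefel--Whitney class of the tautological bundle of $\RP^m$.
Consequently $H^*(\widetilde X)$ is generated by $H^*(X)$ and
$H^1(\RP^m)$. In particular $\widetilde X$ satisfies (b).

Over the set $\{g\neq e\}$, the manifold $\widetilde X$ is the graph of
$[g':1-g_0]$, and this part is dense in $\widetilde X$. Resolve the
indeterminacies of the rational map $(\pi,[g':1-g_0]\circ\pi)$ by
blow-ups $Y'\to Y$. The regular map $Y'\to X\times\RP^m$ so obtained has
image $\widetilde X$, by density and compactness. It is birational onto
the Zariski closure of $\widetilde X$, and it pulls the above generators
back to algebraic classes. Thus (a) holds too.

\pf{Proof of Proposition \ref{step} (end)} Conversely, let
$\widetilde X\subset\R^p$ be a model of $\widetilde M=\Bl_CM$, and
identify the two by a $C^k$ diffeomorphism. We use a differentiable
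variant of the algebraic blowing down of Akbulut and King (\cite{AK3},
Section 2.6).

Identify a tubular neighbourhood of $C$ with the total space $N$ of a
toric pair $(C,N)$. Embed $N$ biregularly in some $\R^a$ as a
nonsingular algebraic set. Let $\beta:\widetilde M\to M$ be the blow-up,
and $E$ its exceptional divisor. Then $\widetilde N=\beta^{-1}(N)$ is a
toric variety without torus factors. Choose a basis
$\Lambda_1,\ldots,\Lambda_r$ of its Picard group with
$\Lambda_1=\cO(E)$. Let $x_i$ be its homogeneous coordinates, $x_0$
being the equation of $E$.

As we saw above, $H^1(\widetilde M)\to H^1(E)=H^1(\widetilde N)$ is
surjective. So the $\Lambda_j$ extend to line bundles $L_j$ on
$\widetilde X$, with $L_1=\cO(E)$, and by (b) we may take the $L_j$
algebraic. Extend the $x_i$ from a compact neighbourhood $K$ of $E$ to
$C^k$ sections on $\widetilde X$, in such a way that $x_0$ vanishes only
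on $E$. Approximate all of them by regular sections, and call $t$ the
approximation of $x_0$. By Section~\ref{toric} we obtain a set
$\Omega\supset K$, Zariski open in $\widetilde X$, and a regular map
$\tilde q:\Omega\to\widetilde N$ which is $C^k$ close to the inclusion
on $K$. The set $E'=\tilde q^{-1}(E)$ is the whole zero set of $t$ in
$\widetilde X$.

Patching $\tilde q$ with the identity, we get a $C^k$ diffeomorphism
$\theta:\widetilde X\to\widetilde M$ which equals $\tilde q$ near $E'$.
Put $q=\beta\circ\tilde q:\Omega\to N\subset\R^a$ and $\rho=|t|^2$, and
fix an integer $j$ with $2j>k$. We shall use the following observation:

\smallskip\noindent
(**) if $u$ is a $C^k$ function near $E'$, then $\rho^ju$ descends, by
$\beta\circ\theta$, to a $C^k$ function near $C$ whose derivatives up to
order $k$ vanish on $C$.

\smallskip\noindent
Indeed, in terms of the fibre coordinate $y$ of $N$, this function is
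$|y|^{2j}$ times a $C^k$ function on $\widetilde N$. So its derivatives
of order $i\leq k$ are $O(|y|^{2j-i})$.

To secure (b), let $\lambda$ be a line bundle on $M$. Its pull-back to
$\widetilde X$ is isomorphic to an algebraic bundle $\tilde\lambda$,
generated by regular sections $\tau_1,\ldots,\tau_m$. Its restriction to
$N$ is isomorphic to an algebraic bundle $\lambda_N$, generated by
regular sections $\sigma_1,\ldots,\sigma_l$. The bundles $q^*\lambda_N$
and $\tilde\lambda$ are isomorphic near $E'$. Approximating an
isomorphism, we find a regular homomorphism
$\chi:q^*\lambda_N\to\tilde\lambda$ over $\Omega$ which is invertible
along $E'$. After clearing denominators, we may assume that the sections
$\chi(\sigma_i\circ q)$ extend to regular sections $s_i$ on
$\widetilde X$. The map
$$h_\lambda=[s_1:\ldots:s_l:\rho^j\tau_1:\ldots:\rho^j\tau_m]$$
is regular on $\widetilde X$. Near $E'$ it equals
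$[\sigma\circ q:\rho^j\chi^{-1}\tau]$. By (**) it descends to a $C^k$
map on $M$, which equals the regular map $[\sigma:0]$ on $C$. The latter
map on $M$ induces $\lambda$ from the tautological bundle, because this
is so after pull-back and $\beta^*$ is injective on $H^1(M)$.

Now write $q=P/\delta$, where $P$ and $\delta$ are polynomial,
$\delta\geq0$, and $\delta>0$ on $\Omega$. Let $\lambda$ run over the
finitely many isomorphism classes of line bundles on $M$, and define a
regular map on $\widetilde X$ by
$$\Psi(x)=\Bigl(\frac{P(x)}{\delta(x)+\rho(x)^j},\ \rho(x)^j,\
\rho(x)^jx,\ \bigl(h_\lambda(x)\bigr)_\lambda\Bigr).$$
Near $E'$ its first component is $q-\rho^jq/(\delta+\rho^j)$. By (**),
$\Psi$ descends to a $C^k$ map $\psi$ on $M$, whose first component
agrees with the inclusion $N\subset\R^a$ to first order along $C$. The
second component vanishes exactly on $C$. Away from $C$, the point $x$
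is the ratio of the third component to the second. Hence $\psi$ is a
$C^k$ embedding.

Its image $X$ is the union of $\Psi(\widetilde X\setminus E')$ and
$\psi(C)$, and $\psi|_C$ is regular. So $X$ is constructible by
Lemma~\ref{image}. If $\pi:Y\to\widetilde X$ is as in (a), then
$\Psi\circ\pi$ shows that $X$ satisfies (a). The coordinates $h_\lambda$
show that $X$ satisfies (b).\eop

\pf{Proof of Theorem \ref{main}} The set $Y_0$ is a model of itself. By
Propositions~\ref{chain} and~\ref{step}, $M$ has a model
$X\subset\R^p$. It remains to pass from a constructible set to an
algebraic one.

\begin{claim}\label{algebraic}
There is a map $h:X\to\R^b$ with components in $\cR^k(X)$, among them
the coordinates of $\R^p$, such that $h(X)$ is an algebraic set.
\end{claim}

\pf{Proof of Claim \ref{algebraic}} Put $X_0=X$. If $X_i\neq\emptyset$,
let $Z_i$ be its Zariski closure. Choose an algebraic set
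$A_i\subset Z_i$ of smaller dimension, such that $S_i=Z_i\setminus A_i$
is nonsingular, of pure dimension, and contained in $X_i$. Put
$X_{i+1}=X_i\cap A_i$. Then $X_i=X\cap Z_i$ and
$X_i\setminus X_{i+1}=S_i$, and $X_i$ is empty for large $i$. By
descending induction on $i$ we construct an $h$ which is regular on
every stratum $S_l$ and for which $h(X_i)$ is algebraic. We start with
the inclusion.

Suppose that $h(X_{i+1})$ is the zero set of a polynomial $q$. Since $h$
is injective, the zero set of $q\circ h$ is $X_{i+1}$. Resolve the
singularities of the projective closure of $h(S_i)$. We get a compact
nonsingular algebraic set $W$ and a regular map $\eta$ on $W$ which is
biregular over $h(S_i)$, with $\eta^{-1}(h(S_i))$ dense in $W$. By
density, $\eta(W)$ lies in the compact set $h(X_i)$. We may assume that
$W$ lies in the unit sphere of some $\R^a$.

The regular map $\eta^{-1}\circ h:S_i\to\R^a$ extends to a regular map
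on $\R^p\setminus A_i$. Let $\psi$ be the restriction of the extension
to $X\setminus X_{i+1}$. Replace $q$ by a high power of itself. By
Lemma~\ref{flat}, the map
$$h'=\bigl(h,\ (q\circ h)\psi\bigr),$$
with second component extended by zero, is of class $C^k$ on $X$. It is
regular on every stratum.

Let $G(y,z)$ be a polynomial whose zero set is the graph of $\eta$, and
let $e>\deg G$. Consider the polynomial equations
$$|w|^2=q(z)^2,\qquad q(z)^e\,G\bigl(w/q(z),z\bigr)=0.$$
Their solutions $(z,w)$ with $q(z)\neq0$ form $h'(S_i)$. Those with
$q(z)=0$ form $h(X_{i+1})\times\{0\}=h'(X_{i+1})$. So $h'(X_i)$ is
algebraic.\eop

The algebraic set $h(X)$ is the graph of a $C^k$ map on $X$. Hence it is
a $C^k$ submanifold, $C^k$ diffeomorphic to $M$. The map $h\circ\pi$ is
continuous and rational, so it becomes regular after blow-ups of $Y$.
Therefore $h(X)$ satisfies (a). In particular it is irreducible,
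birational to $Y_0$ and totally algebraic.\eop

Taking $Y_0=\RP^n$, we obtain

\begin{corollary}\label{co}
Let $M$ be a closed connected smooth $n$-manifold and let $k$ be a
positive integer.

(i) There is a projective variety over $\R$, birational over $\R$ to
$\PP^n$, whose real locus is a $C^k$ submanifold of the ambient real
projective space and is $C^k$ diffeomorphic to $M$.

(ii) If $M$ is a smooth submanifold of $\R^p$, where $p\geq2n+1$, then
the inclusion is a $C^k$ limit of $C^k$ embeddings of $M$ onto rational
algebraic subsets of $\R^p$.
\end{corollary}

\pf{Proof} Let $X$ be given by Theorem~\ref{main}. For (i), move $X$
into a sphere by the inverse stereographic projection. Its projective
closure then has no real points at infinity.

For (ii), let $\varphi:X\to\R^p$ be a polynomial map $C^k$ close to a
diffeomorphism onto $M$. Let $X'$ be the graph of $\varphi$, and
$X'_{\mathbf C}$ its complexification. The imaginary parts of the points
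of $X'_{\mathbf C}$ form a semialgebraic set of dimension at most
$2n<p$. Hence a generic real linear map $\ell$ close to the projection
onto $\R^p$ is finite on $X'_{\mathbf C}$ and sends no nonreal point of
$X'_{\mathbf C}$ to a real one. It is also an embedding on $X'$. So
$\ell(X')$ is the real locus of the algebraic set
$\ell(X'_{\mathbf C})$. At a nonsingular point of $X'$ the map $\ell$ is
an immersion, and this point is alone in its complex fibre. Thus $\ell$
is birational onto its image.\eop

\begin{remark}\label{sharp}\rm
For $n\geq2$, Theorem~\ref{main} is false with $k=\infty$. A compact
algebraic set $X$ which is a $C^\infty$ submanifold is a Nash
submanifold. So it lifts to a union of connected components of the real
locus of its normalization, consisting of nonsingular points (cf.
\cite{BCR}, Section 8.4). If $X$ is connected and rational, resolution
of singularities makes it a component of the real locus of a nonsingular
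projective rational variety. This is impossible for a closed orientable
hyperbolic $n$-manifold, by the theorems of Comessatti ($n=2$) and of
Viterbo and Eliashberg ($n\geq3$), see \cite{Ma}.
\end{remark}

\end{document}
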